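\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amscd}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathcal F}
\newcommand{\ep}{\varepsilon}
\newcommand{\Char}{\operatorname{Char}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eu}{\operatorname{eu}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\CPb}{\overline{\C P}{}^2}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1}\ }

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[Plumbed homology spheres]{Floer homology of plumbed homology spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Instanton Floer homology, lattice homology, Fr{\o}yshov invariant, surface singularities, blowup formula.}

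\begin{document}
\begin{abstract}
We compute the instanton Floer homology, with complex coefficients, of every homology sphere that bounds a negative definite plumbing tree with at most two bad vertices. The answer extends Saveliev's formula for Brieskorn spheres and also describes the $u$--map in even degrees. With no restriction on the number of bad vertices, we compute Fr{\o}yshov's instanton invariant $h$. It equals half the Heegaard Floer correction term for every homology sphere that is the link of a surface singularity.
\end{abstract}

\maketitle

Let $\Gamma$ be a negative definite plumbing tree with $n$ vertices, and suppose that the boundary $\Sigma$ of the plumbed manifold $W_\Gamma$ is an integral homology sphere. These are exactly the homology spheres that occur as links of normal surface singularities. The characteristic vectors $k$ of the lattice $L=H_2(W_\Gamma)$ are the vertices of a decomposition of $L\otimes\mathbb R$ into cubes, whose edges run from $k$ to $k+2v$ for the vertices $v$ of $\Gamma$. Put
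\[
\chi(k)=-\frac{k^2+n}{8},\qquad m=\max_k\,\frac{k^2+n}{8},
\]
and let $S_t$ be the union of the cubes all of whose vertices have $\chi\le t$. N\'emethi's reduced lattice homology \cite{N1} consists of the finite dimensional spaces
\[
H_i=\bigoplus_{t\ge -m}\widetilde H_i(S_t;\C),\qquad t\in\Z.
\]
The inclusions $S_t\subset S_{t+1}$ induce a nilpotent operator $q$ on $H_i$, and the involution $k\mapsto-k$ splits $H_i$ into eigenspaces $H_i^{\pm}$. One says that $\Gamma$ has \emph{at most $b$ bad vertices} if it becomes the graph of a rational singularity once the weights of some $b$ vertices are lowered far enough. In this paper we express the instanton Floer homology $I_*(\Sigma)$, with complex coefficients, in terms of these data.

\begin{theorem}\label{main}
Suppose that $\Gamma$ has at most two bad vertices. Then $I_j(\Sigma)$ depends only on $j$ modulo $4$, and
\[
I_0(\Sigma)\cong\C^m\oplus H_0^+,\quad I_1(\Sigma)\cong H_1^-,\quad
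I_2(\Sigma)\cong H_0^-,\quad I_3(\Sigma)\cong H_1^+ .
\]
Moreover, Fr{\o}yshov's reduced groups $\hat I_0(\Sigma)$ and $\hat I_2(\Sigma)$, with the operator $u^2-64$, are isomorphic to $H_0^+$ and $H_0^-$, with the operator $q$.
\end{theorem}

Our $I_j$ is the group $HF^j$ of Fr{\o}yshov \cite{Fr}, so the Floer differential raises $j$. For Brieskorn spheres this is the indexing of \cite{FS1} and \cite{S1}. As in \cite{S1}, the Casson invariant is normalized by $\lambda(\Sigma(2,3,5))=1$. We write $\bar\mu$ for the Neumann--Siebenmann invariant.

\begin{theorem}\label{closed}
If $\Gamma$ has at most two bad vertices, then for every even $j$
\[
\dim I_j(\Sigma)-\dim I_{j-1}(\Sigma)=\frac12\left(\lambda(\Sigma)-(-1)^{j/2}\,\bar\mu(\Sigma)\right).
\]
If $\Gamma$ has at most one bad vertex, the groups of odd degree vanish.
\end{theorem}

For a Brieskorn sphere, $8\bar\mu$ is the signature of the Montesinos branch knot, and the integral Floer groups are free by Fintushel and Stern \cite{FS1}. Theorem \ref{closed} then reduces to the formula with which Saveliev \cite{S1} answered a question of Atiyah. Saveliev extended the formula to all Seifert fibered homology spheres in \cite{S2}. Lee, Libgober and Saveliev \cite{LLS} recently recast it in terms of Milnor fibers, and remarked that little is known about $I_*$ for other links. Alfieri, Baldwin, Dai and Sivek \cite{ABDS} computed the \emph{framed} instanton homology for graphs with one bad vertex. By Scaduto \cite{Sc1}, the framed group depends only on the kernel of $u^2-64$ in $\hat I_*$.

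Graphs with one bad vertex include those of the Seifert spheres and of the $(-1)$--surgeries on algebraic knots. Two bad vertices suffice for every tree with two nodes, and then the odd groups need not vanish. For example, take two vertices of weight $-1$, join each to leaves of weights $-2$ and $-3$, and join both to a vertex of weight $-13$. Here $m=0$, the space $S_0$ has two contractible components, $S_1$ has the homotopy type of a circle and two points, and the later $S_t$ are contractible. The groups $I_0,I_1,I_2,I_3$ have dimensions $1,0,2,1$.

Our next result needs no hypothesis on the bad vertices. It concerns the homology cobordism invariant $h$ of \cite{Fr}, which is half the difference between the Euler characteristics of $I_*$ and $\hat I_*$.

\begin{theorem}\label{hthm}
For every negative definite plumbing tree $\Gamma$ bounded by a homology sphere $\Sigma$,
\[
h(\Sigma)=\max_k\,\frac{k^2+n}{8}.
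\]
\end{theorem}

The right side is half the Heegaard Floer correction term $d(\Sigma)$; see \cite{N4} for one bad vertex, and Zemke \cite{Z} and Khan \cite{Kh} in general. Thus $h=d/2$ for all homology spheres that are links of surface singularities. As far as we know, even among Brieskorn spheres $h$ had been computed only for special families; see \cite{Fr} and \cite{Sc2}.

One would like to have Theorem \ref{main} for all $\Gamma$, with $H_i^+$ placed in degree $-i$ and $H_i^-$ in degree $2-i$. We have not proved this for three or more bad vertices. In that generality we obtain only Theorem \ref{hthm}, which says that $\hat I_*$ has the predicted Euler characteristic. Our method says nothing about torsion in the integral groups.

The plan of the proof is the one that Ozsv\'ath and Szab\'o \cite{OS} devised for Heegaard Floer homology and that \cite{ABDS} adapted to framed instanton homology: map lattice homology to Floer homology by the relative invariant of $W_\Gamma$, and compare exact triangles. To see all of $\hat I_*$ we construct an instanton module $\F(Y)$ over $\C[[x-2]]$, where $x=u/4$ is the point class. It is an inverse limit of summands of the Floer homologies of $Y\#Z$ for admissible $Z$, so its exact triangle and cobordism maps need no new analysis. Near $x=2$ the blowup formula of Fintushel and Stern \cite{FS2} is a theta series in a parameter $q$, and this $q$ becomes the operator of lattice homology. The expansion is familiar from Moore and Witten \cite{MW}. For Theorem \ref{hthm} we also cut a tree into two trees with fewer nodes, after a ribbon cobordism that makes the cut compatible with the minimum of $\chi$.

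Section 1 collects the lattice homology that we need, and Section 2 constructs $\F$. The two are compared in Section 3. Section 4 contains the cutting argument and finishes the proofs.

\section{Topology of plumbed manifolds}

This section recalls lattice homology, in a form that carries the signs produced by a nontrivial bundle. We then establish its exact sequence and compute the trace of its involution.

\head{1. Plumbing graphs.}
From now on a \emph{graph} is a negative definite weighted forest, unless we say otherwise. The boundary $Y_\Gamma$ of $W_\Gamma$ is a rational homology sphere. We identify a vertex with the class of its sphere in $L$, and adjacent vertices have $v\cdot w=1$. The set $\Char(\Gamma)$ consists of the $k\in L\otimes\Q$ with $k\cdot v\in v^2+2\Z$ for all $v$. It is a union of $|H_1(Y_\Gamma)|$ cosets of $2L$, which we call \emph{orbits}. The weight $\chi$ is defined as before.

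We call $\Gamma$ \emph{rational} if each component is the graph of a rational singularity. Rationality is preserved by deleting vertices, lowering weights, and blowing up or down. It holds if $-v^2$ exceeds the valence of $v$ for every $v$. A \emph{node} is a vertex of valence at least $3$, and a graph with $b$ nodes has at most $b$ bad vertices. For these facts see \cite{N4} and \cite{N3}.

\head{2. The lattice complex.}
Let $R=\C[[q]]$, with field of fractions $\K$. Fix a homomorphism $c:L\to\Z/2$ and put $\ep_v=(-1)^{c(v)}$. For $k\in\Char(\Gamma)$ and a set $U$ of vertices of $\Gamma$, the cube $(k,U)$ has vertices $k+2\sum_{v\in U'}v$, $U'\subset U$. Its weight $\chi(k,U)$ is the maximum of $\chi$ over these vertices. Let $CL(\Gamma)$ be the direct \emph{product} of copies of $R$ with generators $[k,U]$. In terms of the symbols $\langle k,U\rangle=q^{-\chi(k,U)}[k,U]$, the differential is
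\[
\partial\langle k,U\rangle=\sum_{v\in U}\pm\big(\ep_v\langle k+2v,U-v\rangle-\langle k,U-v\rangle\big),
\]
with the usual cubical signs. Denote the homology by $\HH_i(\Gamma)$, and write $[k]$ for $[k,\emptyset]$.

A change of the signs of the generators removes $c$. Hence $\HH_i(\Gamma)$ is the product of the groups $H_i(S_t;\C)$ over all orbits and all levels $t$, and $q$ acts by inclusion. We use the following results of N\'emethi \cite{N1}, which extend from trees to forests by the K\"unneth formula. The module $\HH_0(\Gamma)$ is finitely generated of rank $|H_1(Y_\Gamma)|$, and $\HH_i(\Gamma)$ is finite dimensional for $i>0$. If $\Gamma$ is rational, then $\HH_0$ is free and $\HH_i=0$ for $i>0$.

For a tree bounded by a homology sphere $\Sigma$, the torsion submodule of $\HH_i$ is the space $H_i$ of the introduction. The main theorem of \cite{N2} says in this case that
\begin{equation}\label{casson}
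\lambda(\Sigma)=m+\sum_i(-1)^i\dim H_i .
\end{equation}

The complex $CL(\Gamma)$ has the involution
\[
J\langle k,U\rangle=\Big(\prod_{v\in U}(-\ep_v)\Big)\,\Big\langle -k-2\sum_{v\in U}v,\ U\Big\rangle ,
\]
which for $c=0$ is induced by $k\mapsto-k$. We grade $\HH_*$ by $\Z/4$, giving the $(+1)$--eigenspace of $J$ in $\HH_i$ the degree $-i$, and the $(-1)$--eigenspace the degree $2-i$.

\head{3. The exact sequence.}
Fix a vertex $v$, and let $\Gamma^-$ be $\Gamma$ with the weight of $v$ lowered by one. Its lattice $L^-$ embeds in $L\oplus\Z e$, where $e^2=-1$, by sending the modified vertex to $v+e$. Extend $c$ by $c(e)=1$, and give $\Gamma^-$ and $\Gamma-v$ the restrictions of $c$. Write a characteristic vector of $\Gamma$ or $\Gamma^-$ as $(k,j)$, where $k\in\Char(\Gamma-v)$ is its restriction and $j$ is its value on the distinguished vertex. For odd $i$ put
\[
s_i=(-1)^{(i-1)/2}\,q^{(i^2-1)/8}.
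\]
The next lemma is due to Greene \cite{G} over $\Z/2$ and to N\'emethi \cite{N3} over $\Z$. Our signs are different, so we include the proof.

\begin{lemma}\label{les}
There is an exact sequence
\[
\cdots\to\HH_i(\Gamma-v)\xrightarrow{A}\HH_i(\Gamma^-)\xrightarrow{B}\HH_i(\Gamma)\to\HH_{i-1}(\Gamma-v)\to\cdots
\]
whose three maps have degrees $0$, $2$ and $3$ modulo $4$. On $\HH_0$,
\begin{equation}\label{AB}
A[k]=\sum_j\,[k,j],\qquad B[k,j]=\sum_{i\ \rm odd}s_i\,[k,j-i].
\end{equation}
\end{lemma}

\begin{proof}
Put $g(k,U)=\chi(k,U)-\chi(k)$, and write $g^-$ for this function on $\Gamma^-$. Define
\[
A[k,U]=\sum_j\,[k,j,U],\qquad
B[k,j,U]=\sum_{i\ \rm odd}s_i\,q^{\,g^-(k,j,U)-g(k,j-i,U)}\,[k,j-i,U].
\]
In terms of the symbols $\langle\ \rangle$, the coefficient in $B$ is $(-1)^{(i-1)/2}q^{\chi(\kappa)-\chi(\kappa|L^-)}$. Here $\kappa$ is the characteristic vector of $L\oplus\Z e$ that restricts to $(k,j-i)$ and has $\kappa\cdot e=i$. Adding twice a vertex of $\Gamma^-$ to $\kappa$ does not change the power of $q$, and it changes the sign exactly when that vertex is $v+e$. Therefore $B$ commutes with $\partial$. Since $\kappa\mapsto-\kappa$ changes the sign, we also have $JB=-BJ$. The same reasoning shows that $A$ commutes with $\partial$ and $J$. Finally $BA=0$, because $\sum s_i=0$.

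Fix $k$ and $U$, and put $l=(1-i)/2$, so that $s_i=(-1)^lq^{l(l-1)/2}$. If $v\notin U$, then $g^-=g$. Index the generators of source and target by $y\in\Z$ in such a way that the $l$--th term of $B$ takes $y$ to $y-l$. Modulo $q$, the map $B$ is $[y]\mapsto[y]-[y-1]$. On the direct product this map is onto, and its kernel is the image of $A$.

If $v\in U$, the indexing can be chosen so that $g^-$ and $g$ both equal $\max(y,0)$, up to a common constant. The $l$--th term of $B[y]$ then has exponent
\[
l(l-1)/2+\max(y,0)-\max(y-l,0).
\]
This is nonnegative and tends to infinity with $|l|$, so $B$ is well defined. It vanishes only for $l=0$, for $l=1$ and $y\le0$, and for $l=-1$ and $y\ge0$. So $B$ modulo $q$ is unitriangular with respect to $|y|$, and it is bijective on the direct product.

Thus $0\to CL(\Gamma-v)\to CL(\Gamma^-)\to CL(\Gamma)\to0$ is exact modulo $q$. The modules are complete and torsion free, so the sequence is exact. The degrees follow from $JA=AJ$ and $JB=-BJ$.
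\end{proof}

Lowering the weights of the bad vertices one step at a time, we recover the known fact that $\HH_i=0$ for $i\ge b$ if $\Gamma$ has at most $b\ge1$ bad vertices. For $b=1$ one uses that $\HH_1(\Gamma)$ is torsion while $\HH_0(\Gamma-v)$ is free.

\head{4. The trace of the involution.}
The following relation between the lattice and $\bar\mu$ is in the spirit of Dai \cite{Da}.

\begin{lemma}\label{trace}
If $\Gamma$ is a tree bounded by a homology sphere $\Sigma$, and $c=0$, then $m+\sum_i(-1)^i\tr(J|H_i)=-\bar\mu(\Sigma)$.
\end{lemma}

\begin{proof}
A cube $(k,U)$ is invariant exactly when $-k=\sum_{v\in U}v$. Then $-k$ is the Wu class $\omega$, the unique characteristic vector with coordinates $0$ and $1$, and $\bar\mu=\chi(\omega)$ by definition. The subforest spanned by $U$ has only even valences, so it has no edges. Hence all vertices of this cube have weight $\bar\mu$. By the Hopf trace formula, the Lefschetz number of $J$ on $S_t$ is $1$ for $t\ge\bar\mu$ and $0$ otherwise. Subtract $1$ and sum over $t\ge-m$.
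\end{proof}

\section{The invariant $\F$}

We first list the results from gauge theory on which the paper rests. From them we deduce that linear maps between Floer groups lift to natural transformations. This lets us define $\F$ and relate it to $\hat I_*$.

\head{1. Results from gauge theory.}
All manifolds are oriented and carry $U(2)$--bundles, which we omit from the notation. Up to isomorphisms and signs, only $w_2$ matters. A closed connected $3$--manifold $Z$ is \emph{admissible} if its bundle has odd degree on some surface. Its Floer homology $I(Z)$ is finite dimensional and relatively $\Z/8$--graded, and $I(-Z)=I(Z)^*$. The point class $x$ acts with degree $4$; in particular $x$ is conjugate to $-x$.

A connected cobordism $W$ between admissible manifolds, or disjoint unions of such, induces maps $I(W;z)$, where $z$ is a polynomial in $x$ and in classes of $H_2(W;\C)$. The latter have degree $2$. These maps are defined, and obey the composition law, up to a sign independent of $z$; see \cite{D} and \cite{Sc1}.

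An arbitrary closed connected $Y$ is given a base ball, and a cobordism $W:Y\to Y'$ is given a framed arc between the base balls. Summing with $[0,1]\times Z$ along the arc, we obtain maps $I(Y\#Z)\to I(Y'\#Z)$. Handles are always attached away from the base ball.

\smallskip
(G1) \emph{The exact triangle} (Floer; see \cite[Sections 2--5]{Sc1} and \cite[Section 2.3]{ABDS}). Let $Y_a$ be the result of $a$--surgery on a framed knot in $Y$. The $2$--handle cobordisms induce an exact triangle
\[
I(Y\#Z)\to I(Y_{a-1}\#Z)\to I(Y_a\#Z)\to I(Y\#Z).
\]
The composite of the first two cobordisms is the trace of $a$--surgery blown up once. Its bundle is odd on the exceptional sphere, and may be prescribed modulo $2$ on the trace. The three degrees add up to $1$ modulo $4$ in our convention.

\smallskip
(G2) \emph{The blowup formula} \cite{FS2}. If $e$ is the exceptional class, then
\[
I(W\#\CPb;z\exp(te))=\pm I(W;z\,\mathcal B_{c(e)}(x,t)),
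\]
where $c(e)\in\Z/2$ is the parity of the bundle on $e$, and
\[
\mathcal B_0=\exp(-t^2x/6)\,\sigma_3(t),\qquad \mathcal B_1=\exp(-t^2x/6)\,\sigma(t).
\]
The Weierstrass functions belong to the cubic with roots $x/6\pm\frac12\sqrt{x^2-4}$ and $-x/3$, and $\sigma_3$ corresponds to the last root. The proof in \cite{FS2} is local and applies to cobordisms; see \cite[Section 5.1]{BS}.

\smallskip
(G3) \emph{Connected sums} (Fukaya \cite{Fu}, in the form proved in \cite[Section 7.4]{D} and \cite[Section 9]{Sc1}). For admissible $Z_1$ and $Z_2$, the $3$--handle cobordism maps $I(Z_1\#Z_2)$ onto the kernel of $x\otimes1-1\otimes x$ in $I(Z_1)\otimes I(Z_2)$.

For a homology sphere $\Sigma$, the Floer complex $CF$ comes with a functional $\delta$ on $CF_4$, an element $\delta'\in CF_1$, and a chain level operator $x=u/4$; see \cite{Fr}. Adjoin the trivial connection to form $\overline{CF}=CF\oplus\C\theta$, with differential $d+\delta\,\theta$ and homology $\bar I(\Sigma)$. There are two chain maps $\overline{CF}\to CF$: the projection $\pr$, and an extension $\bar x$ of $x$ that takes $\theta$ to a nonzero multiple of $\delta'$. The Floer complex of $\Sigma\#Z$ is homotopy equivalent to the mapping cone of $\psi=\bar x\otimes1-\pr\otimes\,x$. In the resulting exact triangle
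\[
I(\Sigma)\otimes I(Z)\to I(\Sigma\#Z)\to\bar I(\Sigma)\otimes I(Z)\xrightarrow{\psi}I(\Sigma)\otimes I(Z),
\]
the first two maps are induced by the $1$--handle and $3$--handle cobordisms.

\smallskip
(G4) \emph{Ribbon cobordisms} \cite[Proposition 6.5 and Theorem 6.7]{DLVW}. Let $X:Y\to Y'$ be a rational homology cobordism built from $1$-- and $2$--handles, with trivial bundle, and let $\bar X:Y'\to Y$ be its mirror image. Then $X\cup\bar X$ acts on $I(Y\#Z)$ as $\pm|H_1(X,Y)|$.

\smallskip
(G5) \emph{Nilpotency} \cite{CS}. Let $Z$ be the product of a circle and a surface of genus $g$, with bundle dual to the circle. Then $x^2-4$ is nilpotent on $I(Z)$, of order exactly $2\lceil g/2\rceil-1$.

\head{2. Lifting linear maps.}

\begin{lemma}\label{lift}
Let $Z'$ and $Z$ be admissible, and let $f:I(Z')\to I(Z)$ commute with $x$. Then there are maps $f_Y:I(Y\#Z')\to I(Y\#Z)$, for all $Y$, with the following properties.
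\begin{enumerate}
\item $f_{S^3}=f$, and $f_Y$ commutes with $x$.
\item The $f_Y$ commute with the maps induced by any $W:Y\to Y'$ and $z$, up to a sign independent of $z$.
\item For a homology sphere $\Sigma$, the first two maps of the triangle in {\rm(G3)} intertwine $f_\Sigma$ and $1\otimes f$, up to a sign in each degree.
\end{enumerate}
If $f$ is homogeneous modulo $4$, then so are the $f_Y$.
\end{lemma}

\begin{proof}
Regard $f$ as an element of $I(-Z')\otimes I(Z)$. By (G3) it is the image of some $\xi\in I(-Z'\#Z)$, which we take homogeneous if $f$ is. View the $3$--handle cobordism as a cobordism from $Z'$ to $Z$ with an extra incoming end $-Z'\#Z$. Choose a framed arc in it from $Z'$ to $Z$, and sum with $[0,1]\times Y$ along this arc. Define $f_Y$ to be the induced map, with $\xi$ inserted at the extra end.

Property (1) is clear. In (2) and (3), the two composites being compared are two decompositions of one cobordism, each along a connected admissible manifold. So they agree by the composition law. This includes the component along $\theta$ in (3), since the admissible ends exclude reducible instantons on the cobordism.
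\end{proof}

\head{3. The definition of $\F$.}
The discriminant of the cubic in (G2) is $16(x^2-4)$, and the cubic has only a double root at $x=2$. Hence the parameter $q=\exp(2\pi\sqrt{-1}\,\tau)$ of the elliptic curve is a local coordinate there; in fact $x=2+64q+\cdots$. We use it to identify $R=\C[[q]]$ with $\C[[x-2]]$.

By (G5) there are admissible manifolds $Z_1,Z_2,\ldots$ such that the $\C[x]$--module $I(Z_r)$ has a direct summand $M_r\cong R/q^{N_r}$, homogeneous modulo $4$, with $N_1<N_2<\cdots$. Lift the projector onto $M_r$ by Lemma \ref{lift}. Let $F_r(Y)\subset I(Y\#Z_r)$ be the intersection of the stable image of this lift with the generalized $2$--eigenspace of $x$. An operator splits a finite dimensional space into its stable image and stable kernel, and a map that commutes with it up to sign respects the splitting. So $F_r(Y)$ is a direct summand preserved by all cobordism maps, and $F_r(S^3)=M_r$.

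Next, lift the surjections $M_{r+1}\to M_r$. Composing the lifts with inclusions and projections gives maps $F_{r+1}(Y)\to F_r(Y)$. For each cobordism $W$, choose the signs of its maps for $r=1,2,\ldots$ in turn so that they commute with these. We define
\[
\F(Y)=\varprojlim F_r(Y).
\]
This is an $R$--module with cobordism maps $\F(W;z)$, and $\F(S^3)=R$. Place $M_r$ in degree $0$, and grade $F_r(Y)$ by $\Z/4$ so that a chosen cobordism from $S^3$ has degree $0$. By additivity of the index the lifts have degree $0$, so $\F(Y)$ is graded. For $Y_\Gamma$ the chosen cobordism is always $W_\Gamma$ with a ball removed.

Inverse limits of finite dimensional spaces are exact. Therefore the composition law, (G1), (G2) and (G4) hold for $\F$.

\head{4. Homology spheres.}
We recall the reduced groups of \cite{Fr} for $\Sigma=Y_\Gamma$. Since $\Sigma$ bounds a negative definite manifold, $h(\Sigma)\ge0$. This forces $\delta'$ to vanish in homology. Then $\hat I$ is the common kernel in $I(\Sigma)$ of the functionals $\delta_i=\delta x^i$, $i\ge0$. It has codimension $2h$, and it agrees with $I$ in degrees not divisible by $4$. The operator $x$ is defined on $\hat I$, where $x^2-4$ is nilpotent, and both $I$ and $\hat I$ are $4$--periodic.

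\begin{proposition}\label{sphere}
Let $\Sigma=Y_\Gamma$ be a homology sphere, and give $W_\Gamma$ the trivial bundle. Let $E$ be the generalized $2$--eigenspace of $x$ on $\hat I(\Sigma)$, graded modulo $4$. Then $\F(\Sigma)\cong R\oplus E$ as graded $R$--modules, with $R$ in degree $0$.
\end{proposition}

\begin{proof}
By Lemma \ref{lift}(3), the triangle in (G3) has a direct summand with terms $I(\Sigma)\otimes M_r$, $F_r(\Sigma)$ and $\bar I(\Sigma)\otimes M_r$, and these summands form an inverse system. In the limit we get an exact sequence
\[
0\to\coker\psi\to\F(\Sigma)\to\ker\psi\to0,\qquad \psi:\bar I(\Sigma)\otimes R\to I(\Sigma)\otimes R.
\]
Instantons on the sum of $W_\Gamma$ with $[0,1]\times Z_r$ that have limit $\theta$ on $\Sigma$ have the same index as on the cylinder. So $\theta$ has degree $0$ in the mapping cone. The differential takes $\theta$ to a multiple of $\delta'\in CF_1$, hence the map from $\coker\psi$ preserves degrees.

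Suppose that $\delta_0=0$. Then $\hat I=I$ and $\bar I=I\oplus\C\theta$. The kernel of $\psi$ is free of rank one and of degree $0$, and the cokernel is $E$.

Suppose that $\delta_0\ne0$, so that $\bar I=\ker\delta_0$. On $\hat I\otimes R$ the map $\psi$ is injective with cokernel $E$. The functionals $\delta_0,\ldots,\delta_{2h-1}$ are coordinates on $I/\hat I$, and all but the first are coordinates on $\bar I/\hat I$. We have $\delta_i\psi=\delta_{i+1}-x\delta_i$ on $\bar I\otimes R$. So the map induced by $\psi$ on these quotients is split injective, with free cokernel of rank one and degree $0$. The claim follows in both cases.
\end{proof}

For each $j$, projection to $\hat I_j$ identifies the degree $j$ part of $E$ with $\hat I_j$. This identification commutes with $x^2-4$, which is a unit times $q$.

\section{The invariant $\F$ via lattice homology}

We now show that the relative invariant of $W_\Gamma$ is a sum of exponentials whose coefficients satisfy the relations of $\HH_0(\Gamma)$. The resulting map to $\F(Y_\Gamma)$ is then studied by means of the exact triangle. Throughout, $c$ is $w_2$ of the bundle on $W_\Gamma$, and $\doteq$ means equality up to a unit of $R$.

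\head{1. Theta series.}
The classical expressions of $\sigma_3$ and $\sigma$ through Jacobi's $\vartheta_2$ and $\vartheta_1$ turn (G2) into
\[
\mathcal B_0\doteq\exp(at^2)\sum_{i\ \rm odd}q^{(i^2-1)/8}\exp(i\beta t),\qquad
\mathcal B_1\doteq\exp(at^2)\sum_{i\ \rm odd}s_i\exp(i\beta t),
\]
where $a,\beta\in R$, $a(0)=-1/2$ and $\beta(0)=1$. For a cobordism $W$ define a formal power series in $\zeta\in H_2(W;\C)$ by
\[
D_W(\zeta)=\exp(a\,\zeta^2/\beta^2)\ \F(W;\exp(\zeta/\beta)).
\]
For cobordisms glued along a rational homology sphere, these series compose up to sign. Let $D_\Gamma(\zeta)$ be the series of $W_\Gamma$ applied to $1\in R$.

If $\Gamma$ consists of isolated vertices of weight $-1$, the blowup formula reads
\begin{equation}\label{blow}
D_\Gamma(\zeta)\doteq\sum_{\kappa\in\Char(\Gamma)}\pm\,q^{\chi(\kappa)}\exp(\kappa\cdot\zeta),
\end{equation}
where the sign changes by $(-1)^{c(\ell)}$ when $2\ell$ is added to $\kappa$. Sums of this kind are finite modulo each power of $q$. Their coefficients are unique, because distinct exponentials are linearly independent over $\C$.

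\head{2. The map $\Phi$.}
Relations coming from embedded spheres go back to Ruberman, Fintushel and Stern \cite{FS2}, and Wieczorek \cite{Wi}. The analogue of the next result for framed instanton homology, in which $q=0$, is in \cite{ABDS}.

\begin{proposition}\label{phi}
There is an $R$--linear map $\Phi:\HH_0(\Gamma)\to\F(Y_\Gamma)$ of degree $0$ such that
\[
D_\Gamma(\zeta)=\sum_{k\in\Char(\Gamma)}\Phi[k]\exp(k\cdot\zeta),
\]
the sum being finite in each $F_r(Y_\Gamma)$.
\end{proposition}

\begin{proof}
By uniqueness of coefficients it is enough to work in one $F_r$. Put $M=M_r$.

First let $\Gamma$ be a single vertex $v$ with $v^2=-p$. Induction on $p$ using (G1) gives $\dim F_r(Y_\Gamma)\le p\dim M$. Embed $W_\Gamma$ in the $p$--fold blowup of a ball by $v=e_1+\cdots+e_p$, extend the bundle, and let $V:Y_\Gamma\to S^3$ be the complement. Let $k_1,\ldots,k_p$ be the characteristic vectors of $\Gamma$ with $-p<k_j\cdot v\le p$, and put
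\[
\vartheta_j(\zeta')=\sum_{l\in\Z}\ep_v^{\,l}\,q^{\chi(k_j+2lv)-\chi(k_j)}\exp((k_j+2lv)\cdot\zeta').
\]
Grouping the terms of \eqref{blow}, we find for $\zeta'\in\C v$ and $\zeta''\perp v$ that
\[
D_V(\zeta'')\,D_\Gamma(\zeta')\doteq\sum_{j=1}^p\vartheta_j(\zeta')\,\psi_j(\zeta''),\qquad
\psi_j(\zeta'')=\sum_{\kappa\cdot v=k_j\cdot v}\pm\,q^{\chi(\kappa)}\exp(\kappa\cdot\zeta'').
\]
The $\vartheta_j$ are linearly independent modulo $q$. So are the $\psi_j$. Indeed, modulo $q$ only the vectors $\kappa=\sum\pm e_i$ contribute. These have distinct projections to $v^\perp$, except for $\pm v$, and just one of $\pm v$ occurs.

Consequently, suitable Taylor coefficients of $D_\Gamma$ and $D_V$ give maps $M^p\to F_r(Y_\Gamma)\to M^p$ with invertible composite. By the dimension bound, the second map is an isomorphism. Hence $D_\Gamma=\sum\vartheta_j\,y_j$ for some $y_j\in F_r(Y_\Gamma)$.

For general $\Gamma$ and any vertex $v$, attach the handle of $v$ first. The composition law gives
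\begin{equation}\label{sep}
D_\Gamma(\zeta'+\zeta'')=\sum_j\vartheta_j(\zeta')\,y_j(\zeta'')
\end{equation}
for some power series $y_j$ on $v^\perp$. Thus $D_\Gamma$ is annihilated by a polynomial in the derivative along $v$ whose roots are distinct and lie in $v^2+2\Z$. The vertices form a basis, so $D_\Gamma$ is a finite sum $\sum a_k\exp(k\cdot\zeta)$ over characteristic vectors. Comparing coefficients in \eqref{sep} gives
\[
\ep_v\,q^{\chi(k,\{v\})-\chi(k+2v)}\,a_{k+2v}=q^{\chi(k,\{v\})-\chi(k)}\,a_k ,
\]
which says that $[k]\mapsto a_k$ kills boundaries. Finally, the even Taylor coefficients of $D_\Gamma$ have degree $0$ and the odd ones degree $2$. So $a_k+a_{-k}$ has degree $0$ and $a_k-a_{-k}$ has degree $2$.
\end{proof}

\head{3. Comparison of the exact sequences.}
Apply (G1) to the attaching circle of a vertex $v$. We get an exact triangle
\[
\F(Y_{\Gamma-v})\xrightarrow{A}\F(Y_{\Gamma^-})\xrightarrow{B}\F(Y_\Gamma)\to\F(Y_{\Gamma-v}),
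\]
with bundles as in Lemma \ref{les}. Let $\zeta$ lie in the span of $\Gamma-v$. The composition law and the blowup formula give
\[
A\,D_{\Gamma-v}(\zeta)=\pm D_{\Gamma^-}(\zeta),\qquad
B\,D_{\Gamma^-}(\zeta+t(v+e))\doteq D_\Gamma(\zeta+tv)\sum_{i\ \rm odd} s_i\exp(it).
\]
Comparison with \eqref{AB} shows that $\Phi$ commutes with $A$ and $B$ up to units. The map $A$ has degree $0$. The map $B$ has degree $2$, because $W_\Gamma$ is recovered from its blowup by inserting $e$ once. So the third map has degree $3$, as in Lemma \ref{les}.

We write $\eu$ for the Euler characteristic of a finite dimensional graded space.

\begin{proposition}\label{compare}
{\rm(a)} For all $\Gamma$ and $c$, the module $\F(Y_\Gamma)$ is finitely generated, $\Phi$ has finite dimensional kernel and cokernel, and
\begin{equation}\label{index}
\eu(\coker\Phi)-\dim\ker\Phi=\sum_{i\ge1}(-1)^i\dim\HH_i(\Gamma).
\end{equation}

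{\rm(b)} If $\Gamma$ has at most two bad vertices, $\Phi$ is an isomorphism onto the even part of $\F(Y_\Gamma)$. The odd part has the same dimension as $\HH_1(\Gamma)$ in each degree.
\end{proposition}

\begin{proof}
Call a graph \emph{dominant} if $-v^2$ exceeds the valence of $v$ for all $v$. We first show, by induction on $n$, that $\Phi$ is an isomorphism for dominant graphs. This is clear for the empty graph. Otherwise choose $v$ of valence at most one, and let $\Gamma_p$ be the graph in which $v$ is given weight $-p$. The graph $\Gamma_1$ blows down to a dominant graph, so all the $\Gamma_p$ are rational. By the blowup formula and induction, $\Phi$ maps $\HH_0(\Gamma_1)$ onto a free module of the same rank, so it is an isomorphism. Suppose it is an isomorphism for $\Gamma_p$. Then $B:\F(Y_{\Gamma_{p+1}})\to\F(Y_{\Gamma_p})$ is onto, since it is onto on $\HH_0$. Both sequences are therefore short exact, and the five lemma gives the claim for $\Gamma_{p+1}$.

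Every graph becomes dominant when its weights are lowered. We may thus induct on $n$ and on the total lowering required, and assume the result for $\Gamma-v$ and $\Gamma^-$. If $\Gamma$ is rational, so are these two graphs. Then $A$ is injective on $\HH_0$, hence on $\F$, and the five lemma shows that $\Phi$ is an isomorphism. In general the same argument applies after tensoring with $\K$, and finite generation follows from the triangle.

To prove \eqref{index}, regard $\Phi$ as a map between the two three--term complexes formed by $A$ and $B$. The homology of the Floer complex is $\ker A\oplus\coker B$. Its Euler characteristic is zero, since the third map of the triangle has odd degree. The homology of the complex of groups $\HH_0$ is $\ker A$. By Lemma \ref{les}, its dimension is minus the alternating sum, over $\Gamma-v$, $\Gamma^-$ and $\Gamma$, of the right side of \eqref{index}. So the two sides of \eqref{index} have the same alternating sum over these three graphs. This proves (a).

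For (b), induct on the number of bad vertices and on the lowering needed to make $\Gamma$ rational. Let $v$ be a bad vertex. Then $\Gamma-v$ has at most one bad vertex, so $\HH_1(\Gamma-v)=0$, and $\F(Y_{\Gamma-v})$ is even by induction. The triangle becomes
\begin{multline*}
0\to\F^{\rm odd}(Y_{\Gamma^-})\to\F^{\rm odd}(Y_\Gamma)\to\F^{\rm ev}(Y_{\Gamma-v})\\
\xrightarrow{A}\F^{\rm ev}(Y_{\Gamma^-})\to\F^{\rm ev}(Y_\Gamma)\to0 .
\end{multline*}
Lemma \ref{les} gives the same sequence, with the same degrees, for $\HH_1$ and $\HH_0$. By induction $\Phi$ identifies the two maps $A$. It therefore identifies their kernels and their cokernels, and (b) follows.
\end{proof}

\section{The invariant $h$ via lattice homology}

The purpose of this section is to prove that $\Phi$ is an isomorphism modulo torsion for every graph. We show that this property passes to connected sums, survives the merging of two vertices, and descends along a certain ribbon cobordism. These three operations reduce any tree to trees with fewer nodes. The theorems then follow quickly. All bundles on plumbings are now trivial.

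\head{1. Sharp orbits.}
For an orbit $s$, define $\theta_s:\HH_0(\Gamma)\to R$ by
\[
\theta_s[k]=q^{\chi(k)-\min_s\chi}\quad\text{for }k\in s,\qquad \theta_s[k]=0\quad\text{for }k\notin s .
\]
These functionals form a basis of $\Hom_R(\HH_0,R)$. By Proposition \ref{compare}(a), each extends uniquely to a map $\F(Y_\Gamma)\to\K$. We call $s$ \emph{sharp} if the extension takes values in $R$. All orbits are sharp if and only if $\Phi$ is an isomorphism modulo torsion. By Proposition \ref{compare}(b), this is so for graphs with at most two nodes.

We will use two formulas. First, in $\F(Y_\Gamma)\otimes\K$,
\begin{equation}\label{shift}
\Phi[k+2\ell]=q^{\chi(k+2\ell)-\chi(k)}\,\Phi[k]\qquad(\ell\in L),
\end{equation}
and the elements $\Phi[k]$ for representatives of the orbits form a basis. Second, suppose that $W_\Gamma=W_{\Gamma_0}\cup V$ for some graph $\Gamma_0$. Comparing coefficients in the composition law gives
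\begin{equation}\label{glue}
D_V(\zeta)\,\Phi[k]=\pm\sum_{l\in H_2(V;\Q)}\Phi[k+l]\exp(l\cdot\zeta),\qquad k\in\Char(\Gamma_0).
\end{equation}
Here $\Phi[k+l]=0$ if $k+l$ is not characteristic, and the sign is independent of $k$.

\head{2. Connected sums and merging.}

\begin{lemma}\label{product}
If $s_1$ and $s_2$ are sharp orbits of $\Gamma_1$ and $\Gamma_2$, then $s=s_1\times s_2$ is a sharp orbit of $\Gamma_1\sqcup\Gamma_2$.
\end{lemma}

\begin{proof}
Write $Y_i=Y_{\Gamma_i}$. We claim that any $R$--linear map $\F(Y_i)\to R/q^N$ factors through an $R$--linear map on $F_r(Y_i)$ for all large $r$. The kernels of the projections $\F(Y_i)\to F_r(Y_i)$ decrease to zero. Since $\F(Y_i)$ is finitely generated, Chevalley's lemma puts one of them, say the $r_0$--th, inside $q^N\F(Y_i)$. For large $r$, the images of $F_r(Y_i)$ and $\F(Y_i)$ in $F_{r_0}(Y_i)$ coincide. This proves the claim.

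Choose $N$ so that $q^N$ kills $\coker\Phi$ for $\Gamma_1\sqcup\Gamma_2$. Factor $\theta_{s_1}$ modulo $q^N$ through $F_r(Y_1)$. Then factor $\theta_{s_2}$ modulo $q^{N_r}$ through a map $f:F_{r'}(Y_2)\to M_r$. Extend $f$ by zero to a map $I(Y_2\#Z_{r'})\to I(Z_r)$, and apply Lemma \ref{lift} with $Z'=Y_2\#Z_{r'}$. We obtain an $R$--linear composite
\[
\F(Y_1\#Y_2)\to I(Y_1\#Y_2\#Z_{r'})\xrightarrow{f_{Y_1}}I(Y_1\#Z_r)\to F_r(Y_1)\to R/q^N .
\]
Because $f_{Y_1}$ commutes with the maps of $W_{\Gamma_1}$, this composite takes $\Phi[k_1+k_2]$ to $\pm\theta_{s_1}[k_1]\,\theta_{s_2}[k_2]$. So it agrees with $\pm\theta_s$ modulo $q^N$ on the image of $\Phi$. For any $y\in\F(Y_1\#Y_2)$, the element $q^Ny$ lies in that image and is killed by the composite. Hence $\theta_s(q^Ny)\in q^NR$.
\end{proof}

Given vertices $v_i\in\Gamma_i$, we \emph{merge} them by identifying them and adding their weights. Call the result $\Gamma$. In the surgery diagram of $\Gamma_1\sqcup\Gamma_2$, slide $v_1$ over $v_2$ and omit $v_2$; what remains is the diagram of $\Gamma$. Hence $W_{\Gamma_1\sqcup\Gamma_2}=W_\Gamma\cup V$, where $V$ is one $2$--handle. The lattice $L$ is primitive in $L_1\oplus L_2$, and the merged vertex is $v_1+v_2$.

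\begin{lemma}\label{merge}
Suppose that $k_i\in\Char(\Gamma_i)$ minimizes $\chi$ on a sharp orbit $s_i$, for $i=1,2$. Then the restriction $k$ of $k_1+k_2$ to $L$ lies in a sharp orbit $s$ of $\Gamma$.
\end{lemma}

\begin{proof}
Let $\theta=\theta_{s_1\times s_2}$, which is $R$--valued by Lemma \ref{product}. Let $y\in\F(Y_\Gamma)$, and write $q^Ny$ as a finite combination of elements $\Phi[k']$. The series $\theta D_V(\zeta)y$ has Taylor coefficients in $R$. By \eqref{glue}, its product with $q^N$ is a sum of exponentials. This sum vanishes modulo $q^N$, so all its coefficients are divisible by $q^N$.

Consider the coefficient of $\exp(l\cdot\zeta)$ for $l=k_1+k_2-k$. It comes from the functional $[k']\mapsto\pm\theta[k'+l]$. Since $L$ is primitive, this vanishes unless $k'\in s$, in which case it is $\pm q^{\chi(k')-\chi(k)}$. The exponents are nonnegative, so $k$ minimizes $\chi$ on $s$ and the functional is $\pm\theta_s$. Thus $\theta_s(q^Ny)\in q^NR$.
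\end{proof}

\head{3. Complementary legs.}
Fix a vertex $v$ of $\Gamma$ and an integer $\alpha\ge2$. Let $P$ be the semidefinite chain with weights $-\alpha,-1,-2,\ldots,-2$, where $-2$ occurs $\alpha-1$ times. Let $\Gamma'$ be obtained by merging $v$ with the $(-1)$--vertex of $P$. Thus $\Gamma'$ has a new pair of complementary legs at $v$, in the terminology of Lecuona \cite{Le}.

The chain $P$ blows down $\alpha$ times to a $0$--framed unknot. So the merging $2$--handle, followed by a $3$--handle, is a cobordism $\bar X:Y_{\Gamma'}\to Y_\Gamma$ with
\[
W_{\Gamma'}\cup\bar X=W_\Gamma\,\#\,\alpha\,\CPb .
\]
In $L\oplus\Z^\alpha$ the merged vertex is $v-e_1$. The legs consist of $b_0=e_1+\cdots+e_\alpha$ and of $b_i=e_i-e_{i+1}$, $0<i<\alpha$. Hence
\[
L'=\Big\{\,\ell+\sum n_ie_i\ \Big|\ \sum n_i\equiv-\ell_v\pmod\alpha\Big\},
\]
where $\ell_v$ is the coefficient of $v$ in $\ell$. In particular $\Gamma'$ is negative definite, and the mirror image $X$ of $\bar X$ is a cobordism as in (G4).

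For $0\le\rho<\alpha$, let $\epsilon_\rho=\sum\pm e_i$ have minus signs in the first $\rho$ places. We read $\rho$ modulo $\alpha$. For $k\in\Char(\Gamma)$, the vectors $k+\epsilon_\rho$ have weight $\chi(k)$ and lie in $\alpha$ distinct orbits of $\Gamma'$. Moreover,
\begin{equation}\label{orbit}
k+2\ell+\epsilon_{\rho+\ell_v}\ \in\ k+\epsilon_\rho+2L'\qquad(\ell\in L).
\end{equation}
It follows that the minimum of $\chi$ on the orbit of $k+\epsilon_\rho$ equals its minimum on the orbit of $k$.

\begin{lemma}\label{legs}
If the orbit $s'$ of $k+\epsilon_\rho$ is sharp for $\Gamma'$, then the orbit $s$ of $k$ is sharp for $\Gamma$.
\end{lemma}

\begin{proof}
We will show that there is a unit $\gamma\in R$ such that, over $\K$,
\begin{equation}\label{ribbon}
\F(X)\,\Phi[k]=\pm\gamma\sum_\rho\Phi[k+\epsilon_\rho]\qquad\text{for all }k\in\Char(\Gamma).
\end{equation}
Together with \eqref{orbit} this gives $\theta_{s'}\circ\F(X)\doteq\theta_s$, which proves the lemma.

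Let $\Gamma_0$ be the graph consisting of $v$ alone, and let $X_0$ be its cobordism. Write
\[
\F(X_0)\Phi[k]=\sum_\kappa\gamma(k,\kappa)\,\Phi[\kappa],\qquad\gamma(k,\kappa)\in\K,
\]
where $\kappa$ runs over representatives of the orbits of $\Gamma_0'$. The handles of $X_0$ are disjoint from the $2$--handles of the other vertices, so the two sets can be attached in either order. By \eqref{glue}, for every graph containing the weighted vertex $v$ and every $l\perp v$,
\begin{equation}\label{nat}
\F(X)\Phi[k+l]=\pm\sum_\kappa\gamma(k,\kappa)\,\Phi[\kappa+l],
\end{equation}
with a sign independent of $k$ and $l$. The characteristic vectors among the $\kappa+l$ lie in distinct orbits, so their images under $\Phi$ are linearly independent.

To find the coefficients, apply \eqref{nat} to the graph with two adjacent vertices $v$ and $w$, where $w$ has a very negative weight. Here $l\cdot w$ can be any rational number. Suppose $\gamma(k,\kappa)\ne0$, and choose $l$ so that $\kappa+l$ is characteristic. Then $k+l$ must be characteristic too, so $(\kappa-k)\cdot w\in2\Z$. This number is the coefficient of $v$ in $\kappa-k$. After changing $\kappa$ by an even multiple of $v-e_1$, we may assume that $\kappa-k\in\Q^\alpha$. Pairing with $v-e_1$ and with $b_1,\ldots,b_{\alpha-1}$ shows that all coordinates of $\kappa-k$ are odd integers. So $\kappa$ lies in the orbit of some $k+\epsilon_\rho$. We can therefore write
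\[
\F(X_0)\Phi[k]=\sum_\rho\gamma(k,\rho)\,\Phi[k+\epsilon_\rho],
\]
and \eqref{nat} takes the corresponding form.

Now add $2w$ to a characteristic vector $k+l$. This raises $k\cdot v$ by $2$. By \eqref{shift} it multiplies $\Phi[k+l]$ and every $\Phi[k+l+\epsilon_\rho]$ by the same power of $q$. Hence $\gamma(k,\rho)=\gamma(\rho)$ is independent of $k$. Next add $2v$ to $k$. Then \eqref{shift} and \eqref{orbit} give $\gamma(\rho+1)=\gamma(\rho)$. So all the coefficients equal one element $\gamma\in\K$, and \eqref{nat} becomes \eqref{ribbon}.

Finally, the blowup formula shows that $\F(\bar X_0)\Phi[k+\epsilon_\rho]$ is $\Phi[k]$ times a unit independent of $\rho$. By (G4), $\alpha\gamma$ is a unit.
\end{proof}

\head{4. Cutting a tree.}

\begin{proposition}\label{sharp}
Every orbit of every graph is sharp.
\end{proposition}

\begin{proof}
By Lemma \ref{product} it suffices to treat trees. We induct on the number of nodes, and may assume that there are at least three. Then some node $v$ has at least two branches that contain nodes. Let $k$ minimize $\chi$ on the given orbit, and consider the nonnegative function
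\[
Q(\ell)=\chi(k+2\ell)-\chi(k)=-(k\cdot\ell+\ell^2)/2,\qquad\ell\in L.
\]
The last expression makes sense for any weighted tree and any characteristic functional, whether or not the tree is definite.

Present $\Gamma$ as the result of merging $v_1\in\Gamma_1$ and $v_2\in\Gamma_2$. We give $\Gamma_1$ one of the branches that contain a node, and $\Gamma_2$ all the other branches. To begin with, put $v_1^2=k\cdot v_1=0$, $v_2^2=v^2$ and $k\cdot v_2=k\cdot v$. The trees $\Gamma_i$ need not be definite yet. We have $Q=Q_1+Q_2$, where the two summands share only the coordinate $t=\ell_v$. Let $f_i(t)$ be the minimum of $Q_i$ for fixed $t$. It is a finite integer, because the branches are negative definite. The sum $f=f_1+f_2$ is nonnegative and grows quadratically. Since $f_i(0)\le0$, we get $f_1(0)=f_2(0)=0$.

The second difference of $f_1$ is periodic. Indeed, some integral vector $z=dv_1+\cdots$ with $d>0$ is orthogonal to the branch in $\Gamma_1$. Then $Q_1(\ell+z)-Q_1(\ell)$ is an affine function of $t$ alone, and hence so is $f_1(t+d)-f_1(t)$. Let $\alpha$ be a large even multiple of $d$.

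Add a pair of complementary legs at $v$, and replace $k$ by $k+\epsilon_\rho$. This vector again minimizes $\chi$ on its orbit. By \eqref{orbit}, the new terms of $Q$ have minimum $0$ for each $t$. Those involving the coefficient $y$ of $b_0$ are $\alpha y(y+1)/2-y(t+\rho)$. Their minimum is $-\varphi_\rho(t)$, where
\[
\varphi_\rho(t)=\max_{y\in\Z}\big(y(t+\rho)-\alpha y(y+1)/2\big).
\]
The remaining new terms come from the other leg and from the change in the weight and the value of $k$ at $v$. They do not involve $y$, so their minimum is $+\varphi_\rho(t)$. We may assign the first group of terms to either $\Gamma_1$ or $\Gamma_2$, and the second group to the other. This adds $\pm(\varphi_\rho,-\varphi_\rho)$ to $(f_1,f_2)$, with the sign at our disposal. By changing $k\cdot v_1$ and $k\cdot v_2$ by opposite even integers, we can also add any integer multiple of $(t,-t)$.

The function $\varphi_\rho$ vanishes at $0$. Its second difference is $1$ at the points $t\equiv-\rho\pmod\alpha$ and $0$ elsewhere. So the integer combinations of $t$ and the $\varphi_\rho$ are exactly the integer valued functions that vanish at $0$ and have $\alpha$--periodic second difference. One such function is $\varphi-f_1$, where $\varphi=\varphi_{\alpha/2}$. After finitely many steps we therefore reach trees $\widetilde\Gamma_1$ and $\widetilde\Gamma_2$ whose minimum functions are
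\[
\varphi\qquad\text{and}\qquad f-\varphi .
\]

The function $\varphi$ grows quadratically, vanishes for $|t|\le\alpha/2$, and satisfies $0\le\varphi\le t^2/2\alpha$. If $\alpha$ is large enough, $f-\varphi$ is also nonnegative and grows quadratically. Quadratic growth, together with definiteness of the branches, shows that both $\widetilde\Gamma_i$ are negative definite. Nonnegativity shows that the characteristic vector on each $\widetilde\Gamma_i$ minimizes $\chi$ on its orbit.

The legs create no new nodes, and each $\widetilde\Gamma_i$ misses a node of $\Gamma$. So these two orbits are sharp by induction. Merging $\widetilde\Gamma_1$ and $\widetilde\Gamma_2$ gives $\Gamma$ with all the added legs, and Lemma \ref{merge} shows that the corresponding orbit is sharp. Removing the pairs of legs one at a time by Lemma \ref{legs}, we conclude that the orbit of $k$ is sharp.
\end{proof}

\head{5. Proofs of the theorems.}
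Let $\Gamma$ be a tree bounded by a homology sphere $\Sigma$. By Proposition \ref{sphere}, the torsion submodule of $\F(\Sigma)$ is $E$, and its part of degree $j$ is isomorphic to $\hat I_j(\Sigma)$.

\begin{proof}[Proof of Theorem \ref{hthm}]
By Proposition \ref{sharp}, the kernel and cokernel of $\Phi$ are those of its restriction $H_0\to E$ to the torsion submodules. Hence \eqref{index} and \eqref{casson} give
\[
\eu(E)=\sum_{i\ge0}(-1)^i\dim H_i=\lambda(\Sigma)-m .
\]
On the other hand, $\eu(I_*)=2\lambda$ by Taubes \cite{T}, and $\eu(\hat I_*)=2\eu(E)$. The definition of $h$ therefore gives $\eu(E)=\lambda(\Sigma)-h(\Sigma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{compare}(b), the parts of $E$ of degrees $0$ and $2$ are isomorphic to $H_0^+$ and $H_0^-$ as $R$--modules. The parts of degrees $1$ and $3$ have the dimensions of $H_1^-$ and $H_1^+$. This determines $\hat I_*$ and the Jordan type of $u^2-64=16(x^2-4)$ in even degrees. The groups $I_j$ and $\hat I_j$ agree unless $4$ divides $j$, in which case their dimensions differ by $h=m$.
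\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
Put $d_j=\dim I_j(\Sigma)$. Since $H_i=0$ for $i\ge2$, Theorem \ref{main} turns \eqref{casson} and Lemma \ref{trace} into
\[
d_0-d_1+d_2-d_3=\lambda,\qquad d_0+d_1-d_2-d_3=-\bar\mu .
\]
Adding and subtracting these equations gives the formula. If there is at most one bad vertex, then $H_1=0$.
\end{proof}

\end{document}
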